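\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Complete immersions and average degree -- an exact bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for all large $t$ and all $n\ge t$, the maximum number of edges in an $n$-vertex graph with no immersion of $K_t$ is exactly $(t-2)n-\binom{t-1}{2}$. It follows that such graphs have chromatic number at most $(3t-5)/2$. We also show that minimum degree $1.03t$ does not force an immersion of $K_t$, which answers a question of Dvo\v{r}\'ak and Yepremyan in the negative.
\end{abstract}

How many edges force a graph to contain $K_t$? For minors, Mader \cite{M68} showed that the extremal number is $(t-2)n-\binom{t-1}{2}$ when $t\le 7$. This formula fails for large $t$, where the order of magnitude is $nt\sqrt{\log t}$ by the theorem of Kostochka \cite{K84} and Thomason \cite{T84}; see \cite{T01} for the asymptotic constant and \cite{AKS} for a short proof. Here we consider the edge-disjoint counterpart of the question. An \emph{immersion} of a graph $H$ in $G$ maps the vertices of $H$ to distinct vertices of $G$, called terminals, and the edges of $H$ to edge-disjoint paths between the corresponding terminals. The paths may pass through other terminals. Hadwiger's conjecture has recently been disproved \cite{O26}, but its analogue for immersions, due to Lescure and Meyniel \cite{LM} and to Abu-Khzam and Langston \cite{AL}, is open. It asserts that graphs with no immersion of $K_t$ are $(t-1)$-colorable.

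Most work on this conjecture has gone through degree conditions. Minimum degree $t-1$ forces an immersion of $K_t$ for $t\le 7$ \cite{LM,DKMO}, but not for larger $t$ (see \cite{CH}). DeVos, Dvo\v{r}\'ak, Fox, McDonald, Mohar and Scheide \cite{D+} proved that $200t$ suffices. Dvo\v{r}\'ak and Yepremyan \cite{DY} lowered this to $11t+7$ and asked whether $t$ is enough. The best previous bounds we know of are those of Gauthier, Le and Wollan \cite{GLW}: minimum degree $7t+7$ suffices, and so does chromatic number $3.54t+4$. For graphs without a fixed bipartite subgraph, an asymptotically tight bound was obtained by Liu, Wang and Yang \cite{LWY}.

We show that for large complete immersions Mader's formula is the exact answer.

\begin{thm}\label{main}
Let $t$ be sufficiently large. Every graph with $n\ge t$ vertices and more than $(t-2)n-\binom{t-1}{2}$ edges contains an immersion of $K_t$.
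\end{thm}

This is tight for every $n$. The join of $K_{t-2}$ with an independent set has exactly $(t-2)n-\binom{t-1}{2}$ edges, and only $t-2$ vertices of degree at least $t-1$. In particular, average degree $2t-4$ forces an immersion of $K_t$, and no smaller number does. For coloring we get the following bound, which still falls short of the conjectured one.

\begin{cor}\label{color}
For sufficiently large $t$, every graph with no immersion of $K_t$ has chromatic number at most $(3t-5)/2$.
\end{cor}

The remaining gap cannot be closed, even asymptotically, by showing that minimum degree close to $t$ forces an immersion.

\begin{thm}\label{example}
For every sufficiently large $t$ there is a regular graph of degree at least $1.03t$ with no immersion of $K_t$.
\end{thm}

As in \cite{M68,AKS}, the proof of Theorem \ref{main} examines the neighborhood of a vertex of small degree in a minimal counterexample. Contraction is replaced by splitting off along a matching of non-edges, an operation used in \cite{D+,GLW}. Together with a flow argument, this shows that the minimum degree is at least $1.01(t-2)$. The main step is to show that in this case there is room to spare. In a dense graph we choose the terminals at random and round a fractional routing. In a sparse graph we use sublinear expansion, following Koml\'os and Szemer\'edi \cite{KS}.

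All graphs are finite and simple. The parameters $k$ and $t$ are large compared with all constants, and we ignore rounding where it is immaterial. For a vertex set $S$, let $e(S)$ be the number of edges inside $S$, let $\partial(S)$ be the number of edges leaving $S$, and let $\vol(S)$ be the sum of the degrees in $S$. A \emph{non-edge} is a pair of distinct non-adjacent vertices. We freely use the transitivity of immersion. Put
$$
g_k(n)=kn-\binom{k+1}{2}=\binom n2-\binom{n-k}{2}\qquad(n\ge k).
$$
Let $\nu_u$ be the uniform probability distribution on the neighbors of $u$. A \emph{flow from $\nu_u$ to $\nu_v$} is an antisymmetric real function $f$ on the oriented edges, with net outflow $\nu_u(x)-\nu_v(x)$ at every vertex $x$. By the max-flow min-cut theorem, there is such a flow with $|f|\le\kappa$ if and only if $|\nu_u(S)-\nu_v(S)|\le\kappa\,\partial(S)$ for all $S$.

We rely on three further known results.
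\begin{itemize}
\item[(K)] (Kahn \cite{Ka}.) For all $r$ and $\gamma>0$ there is $\sigma>0$ with the following property. Give non-negative weights to the edges of a hypergraph with edges of size at most $r$. Suppose that the edges through any vertex have total weight at most $1$, and those through any two vertices have total weight at most $\sigma$. Then there is a matching of size at least $1-\gamma$ times the total weight.
\item[(AST)] (Alon, Seymour and Thomas \cite{AST}.) An $m$-vertex graph with no $K_h$ minor has a set of at most $h^{3/2}\sqrt m$ vertices whose deletion leaves components of order at most $2m/3$.
\item[(RS)] (Robertson and Seymour \cite[Section 5]{RS}.) Let $Z$ be a vertex set of even size in a graph with a given complete minor of order at least $3|Z|/2$. Suppose that no separation $(A,B)$ with $|A\cap B|<|Z|$ has $Z\subseteq A$ and a branch set inside $B\setminus A$. Then for every partition of $Z$ into pairs there are vertex-disjoint paths joining these pairs.
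\end{itemize}

We need five lemmas. The first one completes an almost complete graph.

\begin{lemma}\label{complete}
A graph with $N$ vertices and at most $\beta N^2$ non-edges, $\beta>0$, contains a complete immersion of order at least $(1-4\sqrt\beta)N-1$.
\end{lemma}
\begin{proof}
Set $z=\sqrt\beta N$ and delete the at most $2z$ vertices with more than $z$ non-neighbors. Put aside $\lfloor 2z\rfloor+1$ further vertices, and take the rest as terminals. Join the non-adjacent pairs of terminals one at a time, by edge-disjoint paths of length two through the vertices put aside. Each terminal rules out at most $z$ middle vertices, counting both its non-neighbors and the vertices it has already used. So a choice always exists.
\end{proof}

The next lemma turns flows between neighborhoods into an immersion.

\begin{lemma}\label{round}
Fix $C>2$. Let $H$ be a graph on $n\to\infty$ vertices, let $1/C\le p\le 1-1/C$, and let $U$ be a set of at least $n/2$ vertices of degree at least $pn$. Suppose that every non-edge $uv$ inside $U$ is assigned a flow $f_{uv}$ from $\nu_u$ to $\nu_v$, so that every edge $e$ satisfies
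$$
|f_{uv}(e)|\le \frac{C}{n^2}\qquad\text{and}\qquad\sum_{uv}|f_{uv}(e)|\le\Big(\frac{1-p}{p}\Big)^2,
$$
where the sum is over unordered pairs. Then $H$ contains a complete immersion of order $(1-o(1))p|U|$.
\end{lemma}
\begin{proof}
Put $q=1-p$ and fix a small $\gamma>0$. Implicit constants may depend on $C$ and $\gamma$.

Consider one flow $f=f_{uv}$. After cancelling directed cycles we may assume that it is acyclic. Let $\pi(x)$ be $\nu_u(x)$ plus the flow entering $x$; this equals $\nu_v(x)$ plus the flow leaving $x$. Start a random walk according to $\nu_u$. At $x$ it moves to $y$ with probability $\max\{f(x,y),0\}/\pi(x)$, and stops with probability $\nu_v(x)/\pi(x)$. By induction along the acyclic order, it visits $x$ with probability $\pi(x)\le 2C/n$. Hence it traverses $e$ with probability $|f(e)|$, its last vertex has distribution $\nu_v$, and its expected length is at most $C/2$.

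Discard the walk if it is longer than $C/\gamma$, visits a vertex with $\pi(x)<\gamma/n$, or visits $u$ or $v$. This has probability at most $2\gamma$. Every other outcome $x_1\ldots x_j$ gives a path $P=ux_1\ldots x_jv$. Let the weight $w(P)$ be the probability of this outcome, so that
$$
w(P)\le \frac Cn\Big(\frac{C}{\gamma n}\Big)^{j-1}=O(n^{-j}).
$$
Do this for all non-edges inside $U$. Only $O(n^{j-1})$ paths on $j+2$ vertices contain three given vertices, and so
\begin{equation}\label{three}
\text{the paths through any three given vertices have total weight }O(1/n).
\end{equation}
The paths having a given edge $ux$ as an end edge, with end $u$, have total weight at most $(n-d(u))/d(u)\le q/p$. The paths having a given edge as an inner edge have total weight at most $q^2/p^2$.

Now put each vertex into a set $T_0$ independently with probability $p$, and let $T=T_0\cap U$. For a path $P$ with $j$ inner vertices, set $w'(P)=w(P)/q^j$ if its ends are in $T_0$ and its inner vertices are not, and $w'(P)=0$ otherwise. The \emph{load} of a pair of vertices is the total $w'$-weight of the paths that have it as an edge or as their pair of ends. Condition on which of the two vertices lie in $T_0$. The expected load is then
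\begin{itemize}
\item between $1-2\gamma$ and $1$ for a non-edge inside $T$;
\item at most $(q/p)(p/q)=1$ for an edge with exactly one end in $T_0$;
\item at most $(q^2/p^2)(p^2/q^2)=1$ for an edge with no end in $T_0$.
\end{itemize}
In all other cases the load is zero. By (\ref{three}), changing the status of a third vertex changes the load by $O(1/n)$. By Azuma's inequality and the union bound, we can therefore fix $T_0$ so that every load is within $\gamma$ of its conditional expectation and $|T|=(1+o(1))p|U|$.

Form a hypergraph whose vertices are the pairs of vertices of $H$. Each path with $w'(P)>0$ gives a hyperedge of weight $w'(P)/(1+\gamma)$, consisting of its edges and its pair of ends. Two distinct pairs span at least three vertices, so (\ref{three}) allows us to apply (K). We obtain edge-disjoint paths joining all but a $5\gamma$ fraction of the non-edges inside $T$, and using no edge inside $T$. Thus a graph on $T$ with at most $3\gamma|T|^2$ non-edges is immersed in $H$. Since $\gamma$ is arbitrary, Lemma \ref{complete} finishes the proof.
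\end{proof}

The flows will be found in a minimal subgraph. Given $d\ge0$, define the \emph{deficiency} of a graph $H$ by $D(H)=\sum_v\max\{0,d-d_H(v)\}$.

\begin{lemma}\label{cuts}
Let $\lambda\ge0$, let $b$ be a non-negative non-decreasing function, and put $\Phi(H)=e(H)-\lambda D(H)$. Call a graph $H$ on $n\ge k+1$ vertices \emph{rich} if $\Phi(H)\ge g_k(n)+b(n)n$. Suppose that $H$ is rich and no proper induced subgraph of $H$ is. Then $H$ has at most $(n-k)^2/2$ non-edges, and every set $S$ of $s\le n/2$ vertices satisfies
\begin{equation}\label{cut}
(1+2\lambda)\,\partial(S)\ge \frac k2\min\{s,k\}.
\end{equation}
If $n\ge 2k$, then also $(1+2\lambda)\partial(S)\ge (b(n)-b(s))s$. Finally, for any two vertices $u,v$ of degree at least $k$ there is a flow from $\nu_u$ to $\nu_v$ with $|f|\le 2(1+2\lambda)/k^2$.
\end{lemma}
\begin{proof}
The first claim follows from $e(H)\ge g_k(n)$. Write $\Phi(S)=\Phi(H[S])$. Every proper subset $S$ of $V=V(H)$, of size $s$, satisfies
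\begin{equation}\label{sparse}
\Phi(S)\le (k+b(s))s-\frac k2\min\{s,k\}.
\end{equation}
This holds by minimality if $s>k$, and because $\Phi(S)\le s^2/2$ otherwise.

Let $s\le n/2$, and suppose first that $n-s\ge k$. Then $\Phi(V\setminus S)\le g_k(n-s)+b(n)(n-s)$. Deleting an edge raises the deficiency by at most two, so
$$
(1+2\lambda)\partial(S)\ge\Phi(H)-\Phi(V\setminus S)-\Phi(S)\ge (b(n)-b(s))s+\frac k2\min\{s,k\}.
$$
If $n-s<k$, then $n<2k$ and $n-k<s$. Counting non-edges gives $\partial(S)\ge sn/2-s(n-k)/2=sk/2$.

The last claim follows from (\ref{cut}), since $|\nu_u(S)-\nu_v(S)|\le\min\{s,k\}/k$.
\end{proof}

The constants in the last two lemmas match. For $\lambda=0$ there are at most $(n-k)^2/2$ flows, each bounded by $2/k^2$, and the product of these numbers is $((1-p)/p)^2$ at $p=k/n$.

Lemma \ref{round} applies only when $n=O(k)$, and the next lemma covers larger graphs. Put $\ell(x)=\max\{1,\log_2(x/k)\}$.

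\begin{lemma}\label{expander}
For all $0<\theta,\mu<1/10$ there is $M$ such that the following holds for large $k$. Let $H=(V,E)$ have $n\ge Mk$ vertices, at least $\theta n$ of which have degree at least $(1+3\theta)k$. Suppose that $e(S)\le 2k|S|$ for all $S$, and that
\begin{equation}\label{exp}
\partial(S)\ge \frac{\mu k|S|}{\ell(|S|)^2}\qquad\text{whenever }1\le |S|\le n/2.
\end{equation}
Then $H$ contains a complete immersion of order at least $(1+\theta)k$.
\end{lemma}
\begin{proof}
Implicit constants depend only on $\theta$ and $\mu$. Put $L=\ell(n)\ge\log_2M$ and $\varphi=\mu/(5L^2)$. By (\ref{exp}), all degrees are at least $\mu k$. Since $\vol(S)\le 4k|S|+\partial(S)$, it also follows that
\begin{equation}\label{cond}
\partial(S)\ge\varphi\min\{\vol(S),\vol(V\setminus S)\}\qquad\text{for all }S.
\end{equation}
Let $U$ be the set of vertices with degree between $(1+3\theta)k$ and $8k/\theta$. As $\vol(V)\le4kn$, we have $|U|\ge\theta n/2$. We will choose a set $T\subseteq U$ of size $r=(1+2\theta)k$.

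\medskip
Suppose first that $n\le k^{20}$, and choose $T$ at random. By the Chernoff bound, we may assume that every vertex $x$ has $O(kd(x)/n+\log k)$ neighbors in $T$. Take a maximal family of edge-disjoint paths of length at most $L^4$ which join distinct pairs in $T$ and have no inner vertex in $T$. Let $H'$ be obtained from $H$ by deleting the edges of these paths and all edges meeting $T$. This deletes $O(k^2L^4)$ edges. Volumes are still measured in $H$.

Let $X$ be a maximal, possibly empty, set with $\vol(X)\le\frac23\vol(V)$ and $\partial_{H'}(X)\le\varphi\vol(X)/4$. By (\ref{cond}) we have $\partial_H(X)\ge\varphi\vol(X)/2$, and so $\vol(X)=O(k^2L^6)$. Since $\vol(V)\ge\mu k^22^L$, this gives $\vol(X)\le\vol(V)/6$ for large $M$. By maximality, every non-empty set $Y$ of vertices of $H''=H'-X$ with $\vol(Y)\le\vol(V)/2$ has $\partial_{H''}(Y)>\varphi\vol(Y)/4$. In particular $T\subseteq X$, and every ball of radius one in $H''$ has volume $\Omega(k^2/L^2)$. Increasing the radius by one multiplies the volume by at least $1+\varphi/4$, until it exceeds $\vol(V)/2$. Hence $H''$ has diameter $O(L^3)$, which is at most $L^4-2$.

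The sum over $x\in X$ of the number of neighbors of $x$ in $T$ is
$$
O\Big(\frac kn+\frac{\log k}{k}\Big)\vol(X)=O\Big(\frac{L^6}{2^L}+\frac{\log^7k}{k}\Big)k^2\le\theta^2k^2 .
$$
Every vertex of $T$ has at least $\theta k$ edges not used by our paths. So all but at most $\theta k$ vertices of $T$ have an unused edge to $H''$. Any two of these are already joined by a path of the family, as otherwise we could add one through $H''$. This is the required immersion.

\medskip
Now suppose that $n>k^{20}$. Choose $T$ greedily so that no two of its vertices are adjacent or have a common neighbor of degree at most $k^3$; each choice rules out $O(k^4)$ vertices. Let $J_0$ be the graph with vertex set $E$ in which two edges are adjacent if they share an end outside $T$. Form $J$ by adding $r-1$ \emph{copies} of each $u\in T$, every copy being adjacent to all edges at $u$. Let $Z$ be the set of copies. Pair up $Z$ so that for all distinct $u,v\in T$ some copy of $u$ is paired with a copy of $v$. Vertex-disjoint paths in $J$ joining these pairs yield an immersion of $K_r$ in $H$. It therefore suffices to verify the hypotheses of (RS).

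We claim that $J_0$ has a complete minor of order $k^4$. Otherwise apply (AST) with $m=|E|\ge k^{20}$, and add to the separator all edges meeting $T$. We get a set $F$ of at most $2m^{0.8}$ edges such that every component of $H-F$ has at most $2m/3$ edges, and hence volume at most $3m/2$. Some union $S$ of components then satisfies $m/2\le\vol(S)\le3m/2$. By (\ref{cond}), $|F|\ge\partial(S)=\Omega(m/\log^2m)$, a contradiction.

Suppose that $(A,B)$ is a separation of $J$ of the kind excluded in (RS). Every branch set avoiding $A\cap B$ lies in $B\setminus A$, so $|B\setminus A|\ge k^4/2$. Let $I$ be the set of vertices of $T$ with a copy in $A\setminus B$. All copies of the other vertices of $T$ lie in $A\cap B$. Thus $I\ne\emptyset$, and $A\cap B$ contains fewer than $r|I|$ edges of $H$. Let $Y$ be the set of vertices outside $T$ incident with an edge in $A\setminus B$, and put $S=I\cup Y$.

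Every edge meeting $S$ lies in $A$. An edge leaving $S$ either lies in $A\cap B$ or joins $Y$ to $T$, so
$$
\partial(S)\le r|I|+e(Y,T)=O(k^2).
$$
By (\ref{exp}), the smaller of $S$ and $V\setminus S$ has $O(k)$ vertices, and thus volume $O(k^2)$. This set must be $S$, because $V\setminus S$ spans all the edges in $B\setminus A$. Hence the vertices of $Y$ have degree at most $k^3$, and each has at most one neighbor in $T$. At least $\theta k|I|$ of the edges meeting $I$ lie in $A\setminus B$, so $|Y|\ge\theta k|I|$. It follows that $\partial(S)\le r|I|+|Y|=O(|S|)$. But $|S|=O(k)$, so (\ref{exp}) gives $\partial(S)=\Omega(k|S|)$, a contradiction.
\end{proof}

Combining these lemmas, we show that a small surplus in the minimum degree gives a larger immersion than we need.

\begin{lemma}\label{slack}
There is an absolute constant $\theta>0$ such that for large $k$, every graph $G$ with $N$ vertices, at least $g_k(N)$ edges and minimum degree at least $1.01k$ contains a complete immersion of order at least $(1+\theta)k$.
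\end{lemma}
\begin{proof}
Let $\lambda>0$ be a sufficiently small absolute constant, and set
$$
\theta=\lambda^3,\qquad k'=(1-\theta)k,\qquad d=1.01k,\qquad b(x)=\frac{\theta k}{200}\Big(1-\frac1{\ell(x)}\Big).
$$
We use Lemma \ref{cuts} with these parameters and with $k'$ in place of $k$. The graph $G$ is rich, since $D(G)=0$ and $g_k(N)-g_{k'}(N)\ge\theta k(N-k)\ge\theta kN/101$. Let $H$ be a minimal rich induced subgraph of $G$, with $n$ vertices. By (\ref{sparse}), every proper subset $S$ of $V(H)$ has $e(S)\le k|S|+\lambda d|S|\le1.5k|S|$. Averaging over the sets of size $n-1$ gives $e(H)\le2kn$. Let $M\ge1/\theta$ be given by Lemma \ref{expander} for $\theta$ and $\mu=\theta/800$.

\medskip\noindent
\emph{Case 1: $n\ge Mk$.} For $s\le n/2$ we have $\ell(n)\ge\ell(s)+1$, so $b(n)-b(s)\ge\theta k/(400\ell(s)^2)$. Thus Lemma \ref{cuts} gives (\ref{exp}). Suppose that fewer than $\theta n$ vertices of $H$ have degree at least $(1+3\theta)k$. These span at most $2\theta kn$ edges, so $e(H)\le(1+5\theta)kn$, while $D(H)\ge kn/200$. Then
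$$
\Phi(H)\le(1+5\theta-\lambda/200)kn<(1-2\theta)kn\le g_{k'}(n),
$$
a contradiction. Hence Lemma \ref{expander} applies.

\medskip\noindent
\emph{Case 2: $n<Mk$ and $D(H)\ge4\lambda^2kn$.} Put $k''=(1+3\theta)k$. Here $e(H)\ge g_{k'}(n)+4\theta kn$. As $e(H)\le\binom n2$, we get $(n-k')^2\ge8\theta kn$, and so $n\ge k''+1$. Also $e(H)\ge g_{k''}(n)$. Apply Lemma \ref{cuts} again, with $k''$ in place of $k$ and with zero in place of $\lambda$ and $b$. Let $H_1\subseteq H$ be a minimal rich induced subgraph in this sense, with $n_1$ vertices. By minimality, all its degrees are at least $k''$. We obtain flows for all its non-edges with $|f_{uv}|\le2/k''^2$ and $\sum|f_{uv}|\le(n_1-k'')^2/k''^2$. Lemma \ref{round}, with $U=V(H_1)$ and $p=(1+2\theta)k/n_1$, gives a complete immersion of order $(1-o(1))(1+2\theta)k$.

\medskip\noindent
\emph{Case 3: $n<Mk$ and $D(H)<4\lambda^2kn$.} Let $U$ be the set of vertices of degree at least $1.005k$ in $H$. It misses at most $800\lambda^2n\le\lambda n$ vertices; in particular $n\ge1.005k$. Put $\kappa=2(1+2\lambda)/k'^2$ and $p=(1+3\lambda)k/n$. Lemma \ref{cuts} gives flows with $|f_{uv}|\le\kappa$ for all non-edges inside $U$. Since $n-k'\ge k/200$, on every edge they satisfy
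\begin{equation}\label{total}
\sum_{uv}|f_{uv}|\le\frac{\kappa(n-k')^2}{2}=(1+O(\lambda))\Big(\frac{1-p}{p}\Big)^2,
\end{equation}
with an absolute implicit constant. We will lower this bound by $c\kappa n^2$, where $c>0$ does not depend on $\lambda$, while keeping $|f_{uv}|\le2\kappa$. For small $\lambda$, Lemma \ref{round} then gives a complete immersion of order at least $(1-o(1))(1+3\lambda)(1-\lambda)k\ge(1+\theta)k$.

Suppose that $n\ge10k$. Then $e(H)\le n^2/5$, so $U$ contains at least $0.28n^2$ non-edges. By Mantel's theorem, we can greedily find among them $n^2/100$ triangles, no two sharing a non-edge. For such a triangle $uvw$, direct the three flows cyclically. Their sum $h=f_{uv}+f_{vw}+f_{wu}$ is a circulation, so we may subtract $h/3$ from each of them. For $x_1,x_2,x_3\in[-1,1]$ with mean $\bar x$ we have $\sum_i|x_i-\bar x|\le8/3$, since by convexity it is enough to check $x_i=\pm1$. Thus each triangle lowers the bound in (\ref{total}) by $\kappa/3$, as needed.

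Suppose now that $n<10k$, and put $\beta=10^{-7}$. If the neighborhood of some vertex in $U$ contains at most $\beta k^2$ non-edges, then Lemma \ref{complete} gives a complete immersion of order $1.003k$, and we are done. Otherwise each such neighborhood contains at least $\beta k^2-\lambda n^2\ge\beta k^2/2$ non-edges inside $U$. So the numbers of common neighbors of the non-edges inside $U$ sum to at least $\beta k^2n/4$. Pairs with fewer than $\beta k/40$ common neighbors contribute at most $\beta k^2n/8$ to this sum. Hence at least $\beta k^2/8$ non-edges $uv$ inside $U$ have at least $\beta k/40$ common neighbors. Each common neighbor has mass at least $1/n$ under both $\nu_u$ and $\nu_v$. Therefore, for such a pair and any set $S$ of size $s\le n/2$,
$$
|\nu_u(S)-\nu_v(S)|\le\min\Big\{\frac{s}{1.005k},\,1-\frac{\beta}{400}\Big\}\le\Big(1-\frac\beta{400}\Big)\frac{\min\{s,k'\}}{k'} .
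$$
By (\ref{cut}), its flow can be chosen with $|f_{uv}|\le(1-\beta/400)\kappa$. Since $k^2>n^2/100$, this again gives the required saving.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{main}.}\,
Put $k=t-2$, and let $G=(V,E)$ be a counterexample with the least number $n$ of vertices. Since $g_k(s)=\binom s2$ for $s\in\{k,k+1\}$, every graph with $s$ vertices, $k\le s<n$, and no immersion of $K_t$ has at most $g_k(s)$ edges. It follows that all degrees in $G$ are at least $k+1$, and that
\begin{equation}\label{half}
e(Y)\le k|Y|-3k^2/8\qquad\text{for all }Y\subsetneq V\text{ with }|Y|\ge k/2 .
\end{equation}
(For $|Y|\le k$ use $e(Y)\le|Y|^2/2$.)

By Lemma \ref{slack}, some vertex $v$ has degree $k+1+m$ with $0\le m\le k/100$. Suppose that its neighborhood contains $m+1$ disjoint non-edges. Deleting $v$ and adding these pairs as edges gives a simple graph immersed in $G$, with one vertex and $k$ edges fewer. This contradicts minimality. Hence $v$ and its neighbors form a set $X$ of $t+m$ vertices containing no $m+1$ disjoint non-edges.

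Among all pairs $(X,m)$ with this last property choose one with $m\ge0$ least. Then $m\ge1$, as otherwise $X$ spans $K_t$. For each $x\in X$, the choice of $m$ shows that $X\setminus\{x\}$ contains $m$ disjoint non-edges, and their $2m$ vertices meet every non-edge in $X$. So each vertex of $X$ has at most $2m$ non-neighbors in $X$, and $X$ contains at most $4m^2$ non-edges.

Split $X$ arbitrarily into a set $T$ of $t$ terminals and a set $R$ of $m$ vertices. For $u\in T$ let $a(u)$ be the number of non-neighbors of $u$ in $T$. Then $\sum_u a(u)\le8m^2$. As $d(u)\ge t-1$, the vertex $u$ has at least $a(u)$ neighbors outside $T$.

We claim that there are edge-disjoint paths from $T$ to $R$, using no edge inside $T$ and meeting $R$ only in their last vertices, such that $a(u)$ of them start at each $u\in T$ and at most $18m$ end at each vertex of $R$. For $S\subseteq V$, let $\partial^*(S)$ count the edges between $S\setminus R$ and $V\setminus S$ that are not inside $T$. By the integral max-flow min-cut theorem, it is enough to show that
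\begin{equation}\label{menger}
\partial^*(S)+18m|S\cap R|\ge\sum_{u\in S\cap T}a(u)\qquad\text{for all }S\subseteq V.
\end{equation}
This is clear if $|S\cap R|\ge m/2$. Otherwise $|R\setminus S|>m/2$. If also $|S\cap T|\ge18m$, then every vertex of $R\setminus S$ has at least $16m$ neighbors in $S\cap T$, and $\partial^*(S)\ge8m^2$. So assume that $|S\cap T|<18m$.

Suppose that $|S|\le k/2$. The number of edges from $S\cap T$ to $V\setminus T$ is at least the right-hand side of (\ref{menger}). Each of them is counted by $\partial^*(S)$ unless it ends at a vertex $y\in S\setminus T$. Such a vertex receives fewer than $18m$ of these edges, and itself contributes at least $18m$ to the left-hand side: either $y\in R$, or at least $k/2$ edges at $y$ are counted by $\partial^*(S)$. Thus (\ref{menger}) holds.

If $|S|>k/2$, then (\ref{half}) applies to both $S$ and $(V\setminus S)\cup(S\cap R)$. Every edge spanned by neither set joins $S\setminus R$ to $V\setminus S$, and at most $18mt$ such edges lie inside $T$. Hence
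$$
\partial^*(S)\ge g_k(n)-k(n+m)+\frac{3k^2}4-18mt=\frac{k^2}{4}-\frac k2-km-18mt\ge8m^2 .
$$
This proves the claim.

Join adjacent terminals by their edges. To each non-edge $uv$ inside $T$ assign one of the paths starting at $u$ and one of those starting at $v$, using every path once. Let $r,r'\in R$ be their ends. If $r\ne r'$, connect them through a common neighbor in $T$, by two edges not used so far. This is always possible: each vertex of $R$ has at most $36m$ used edges and at most $2m$ non-neighbors in $T$, and $76m<t$. We have joined all pairs of terminals by edge-disjoint trails, and each trail contains a path with the same ends. So $G$ contains an immersion of $K_t$, a contradiction. \hfill$\Box$

\medskip
The corollary follows by a known Kempe chain argument, see \cite{AL,GLW}.

\medskip\noindent
{\bf Proof of Corollary \ref{color}.}\,
We may assume that the graph $G$ is vertex-critical, with chromatic number $q$. By Theorem \ref{main} it has a vertex $v$ of degree at most $2t-5$. Color $G-v$ with $q-1$ colors. All of them appear on the neighbors of $v$, so at least $2(q-1)-(2t-5)$ appear there exactly once. If $u_i$ and $u_j$ are the unique neighbors with colors $i$ and $j$, then they are joined by a path in these two colors, since otherwise a Kempe change frees a color for $v$. Paths for different pairs of colors are edge-disjoint. Together with the edges at $v$, they form a complete immersion of order at least $2q-2t+4$. Thus $2q-2t+4\le t-1$. \hfill$\Box$

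\medskip\noindent
{\bf Proof of Theorem \ref{example}.}\,
Put $s=\lfloor t/22.25\rfloor$. Take a clique $Q$ with four parts $Q_1,\ldots,Q_4$ of size $5s$, and a disjoint set $P$ with four parts $P_1,\ldots,P_4$ of size $s$. Join $P_i$ completely to $Q\setminus Q_i$ for each $i$. Take a second copy $(Q',P')$ of this graph, and make $P\cup P'$ a clique. The resulting graph is regular of degree $23s-1\ge1.03t$.

Suppose that it contains an immersion of $K_t$. At most $8s$ terminals lie in $P\cup P'$, so we may assume that $Q$ contains at least $4s$ terminals. Let $y\ge t-20s$ be the number of terminals outside $Q$, and let $j\le\min\{y,4s\}$ be the number in $P$. Let $S$ consist of $Q$ and the non-terminal vertices of $P$. It separates $y(t-y)$ pairs of terminals, so
$$
y(t-y)\le\partial(S)=15sj+(4s-j)(4s+j)=16s^2+15sj-j^2 .
$$
The right-hand side is increasing for $0\le j\le4s$, and is at most $60s^2$. If $y\ge4s$, the left-hand side is at least $4s(t-4s)\ge73s^2$, which is impossible. So $y<4s$, and replacing $j$ by $y$ gives $y(t-15s)\le16s^2$. However, $y(t-15s)\ge2.25s\cdot7.25s>16s^2$, a contradiction. \hfill$\Box$

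\end{document}
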